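\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\iid}{i.i.d.}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{The isomorphism problem for random walks in random scenery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify random walks in \iid\ sceneries on $\Z$, with centered and finitely supported steps of a given period, up to measure-theoretic isomorphism. Two numbers form a complete invariant: the entropy of a step, and the product of the standard deviation of a step with the entropy of the scenery. When the periods differ, the same two numbers decide whether some power of one system is isomorphic to the same power of the other. Necessity rests on a theorem of Austin, and our contribution is the construction of the isomorphisms. We also show that aperiodic walks of equal entropy and equal variance are cohomologous as cocycles over Bernoulli shifts.
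\end{abstract}

\maketitle

\section{Introduction}

In 1982, Kalikow~\cite{Kal} showed that the $T,T^{-1}$ transformation, in which a simple random walk reads an \iid\ coloring of $\Z$, is not a Bernoulli shift, although it is a $K$-automorphism~\cite{Mei}. The same is true for other centered walks~\cite{dHS}. Ornstein's theorem therefore does not say which random walks in random scenery are isomorphic, and their entropy does not see the scenery at all. Three decades later, Austin~\cite{Aus1} proved that, once the walk is fixed, the entropy of the scenery is an isomorphism invariant. Earlier results of this kind concerned more restrictive notions of equivalence~\cite{HHR,Aar}. These theorems tell systems apart, and they leave open the isomorphism problem itself: when both the walk and the scenery vary, which systems are isomorphic? We solve this problem for walks of any given period.

A \textbf{step law} is a finitely supported probability measure $p$ on $\Z$ with mean zero whose support generates $\Z$. We write $H(p)$ for its entropy and $\sigma$ for its standard deviation. Its \textbf{period} $d$ is the greatest common divisor of the differences between points of its support. All steps then lie in a single class $a$ modulo $d$, the \textbf{residue} of $p$. Primes indicate the same quantities for a second step law $p'$. Given a measure-preserving transformation $T$, the \textbf{scenery}, we denote by $p\ltimes T$ the skew product
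\[ (\xi,\omega)\mapsto(\theta\xi,\,T^{\xi_0}\omega), \]
where $\xi=(\xi_t)_{t\in\Z}$ is \iid\ with law $p$ and $\theta$ is the shift. When $T$ is a Bernoulli shift of entropy $s$, we write $\bR(p,s)$ for this system.

\begin{thm}\label{thm:class}
Let $p$ and $p'$ be step laws of the same period and let $0<s,s'<\infty$. Then $\bR(p,s)$ and $\bR(p',s')$ are isomorphic if and only if
\begin{equation}\label{eq:inv}
H(p)=H(p')\qquad\text{and}\qquad \sigma s=\sigma's'.
\end{equation}
\end{thm}

For example, the walk with steps uniform on $\{-5,-3,8\}$ in a uniform scenery of $2$ colors is isomorphic to the walk with steps uniform on $\{-1,0,1\}$ in a uniform scenery of $128$ colors. The ratio $\sigma/\sigma'$ need not be rational. As far as we know, the ``if'' direction is new even when $\sigma=\sigma'$. The ``only if'' direction follows by combining it with Austin's theorem.

We do not know whether the period is an invariant. It plays no role after passing to a power.

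\begin{cor}\label{cor:powers}
Let $p$ and $p'$ be any step laws and let $0<s,s'<\infty$. If~\eqref{eq:inv} holds, then the $n$-th powers of $\bR(p,s)$ and $\bR(p',s')$ are isomorphic whenever $dd'$ divides $n$. If~\eqref{eq:inv} fails, then they are not isomorphic for any $n\ge1$.
\end{cor}

Both statements come from a more general result, in which the sceneries are two towers over a common base and need not be Bernoulli. We write $\bB(t)$ for the Bernoulli shift of entropy $t$. Towers are recalled in Section~\ref{sec:defs}.

\begin{thm}\label{thm:main}
Let $p$ and $p'$ be step laws of the same period $d$, with $H(p)\ge H(p')$. Let $(Q,\nu,R)$ be an ergodic system, and let $T$ and $T'$ be the towers over it with bounded heights $\ell,\ell'\colon Q\to\N$. Suppose that
\begin{enumerate}
\item[(T1)] $a'\ell\equiv a\ell'\pmod d$;
\item[(T2)] the sums $Z_j:=\sum_{i=0}^{j-1}(\ell/\sigma-\ell'/\sigma')\circ R^i$ satisfy $\E\max_{0\le j\le n}|Z_j|=O(n^{1-\gamma})$ for some $\gamma>0$.
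\end{enumerate}
Then $p\ltimes T$ is isomorphic to $(p'\ltimes T')\times\bB(H(p)-H(p'))$.
\end{thm}

When the base is a single point, the proof yields a statement about the walks alone.

\begin{thm}\label{thm:cocycle}
Let $p$ and $p'$ be step laws with the same entropy, variance, period and residue. Then there exist an isomorphism $\xi\mapsto\xi'$ between the corresponding \iid\ processes and a measurable integer-valued function $g$ such that, almost surely,
\[ \xi_0-\xi'_0=g(\theta\xi)-g(\xi). \]
In particular, $p\ltimes T$ and $p'\ltimes T$ are isomorphic for every scenery $T$.
\end{thm}

The closest earlier result that we know is due to Aaronson and Keane~\cite{AK}. Using relative isomorphisms of Bernoulli shifts, they showed that centered aperiodic walks with enough moments are all isomorphic as infinite-measure-preserving transformations. Such an isomorphism need not respect displacements, and so does not carry a scenery along.

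Our strategy resembles that of Meyerovitch and Spinka~\cite{MS}, who obtain isomorphisms by setting aside a process of small entropy and applying a relative isomorphism theorem to what remains. Their relative theorem shows that all the non-Bernoulli behavior of $p\ltimes T$ lives in a factor of arbitrarily small entropy. To this factor we adjoin the corresponding factor of the other system. For this we need a joining in which each system can be sampled from the other using \iid\ randomness. Once it is available, Thouvenot's relative theory~\cite{Tho} finishes the proof, by an argument of the kind used to cancel Bernoulli factors under the weak Pinsker property (see~\cite{Aus2}).

The main work is to construct the joining. It keeps the two walkers a tight distance apart for all time, even though they move on different lines. We build it from large time scales down to small ones, as in the coupling of Koml\'os, Major and Tusn\'ady~\cite{KMT}, and we match the two lines by a rule going back to Meshalkin~\cite{Mes} (see also~\cite{HP}).

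\subsection{Organization of the paper}
Section~\ref{sec:defs} fixes notation and states the results that we use. Section~\ref{sec:link} reduces Theorem~\ref{thm:main} to the existence of a suitable joining. In Section~\ref{sec:match} we match the two sceneries, and in Section~\ref{sec:couple} we construct the joining. The results above are deduced in Section~\ref{sec:complete}. Section~\ref{sec:open} lists some open problems.

\section{Definitions and notation}\label{sec:defs}

A \textbf{system} is an invertible measure-preserving transformation of a standard probability space, and $h(\cdot)$ denotes its entropy. We allow $t\in[0,\infty]$ in $\bB(t)$, with $\bB(0)$ trivial. By Ornstein's theorem~\cite{Orn}, $\bB(t)\times\bB(u)\cong\bB(t+u)$. The letter $C$ and the notation $O(\cdot)$ stand for constants which depend only on the step laws and the towers.

\head{Step laws.}
Since the support of $p$ generates $\Z$, the residue $a$ is invertible modulo $d$. Let $p_n$ be the law of the sum of $n$ steps, and let $\varphi_n(u):=(2\pi n)^{-1/2}e^{-u^2/2n}$. We have $p_n(y)=0$ unless $y\equiv an\pmod d$. The local limit theorem~\cite[Chapter~VII]{Pet} states that
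\begin{equation}\label{eq:llt}
\sigma p_n(y)=d\,\varphi_n(y/\sigma)+O(1/n)\qquad\text{uniformly over }y\equiv an\pmod d.
\end{equation}
Note that $\varphi_n$ is $\frac1n$-Lipschitz.

\head{Skew products.}
If $T$ is ergodic, then so is $p\ltimes T$, by the random ergodic theorem~\cite{Kak}. The expected range of the first $n$ steps is $o(n)$, so the Abramov--Rokhlin formula gives $h(p\ltimes T)=H(p)$. The isomorphism class of $p\ltimes T$ depends on $T$ only through the isomorphism class of $T$.

\head{Towers.}
The tower of height $\ell$ over $(Q,\nu,R)$ is the set $\{(q,x):0\le x<\ell(q)\}$, equipped with the product of $\nu$ and counting measure, divided by $\E\ell$. The map $T$ sends $(q,x)$ to $(q,x+1)$ if $x+1<\ell(q)$, and to $(Rq,0)$ otherwise. It is ergodic when $R$ is, and its entropy is $h(R)/\E\ell$.

\head{Relative isomorphisms.}
The following is a special case of~\cite[Theorem~3.2]{MS}, which extends the theorem of Keane and Smorodinsky~\cite{KS}.

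\begin{thm}[Meyerovitch--Spinka]\label{thm:MS}
Let $W$ be a countable-valued aperiodic ergodic process, and cut $\Z$ into finite intervals at the occurrences of a fixed set of symbols in $W$. Let $\xi$ be a finite-valued process, jointly stationary with $W$. Suppose that, given $W$, the restrictions of $\xi$ to these intervals are independent, and that the law of each depends only on the restriction of $W$ to that interval. Then $(W,\xi)$ is isomorphic to $W\times\bB(h(\xi\mid W))$ by a map which fixes $W$.
\end{thm}

We also use the relative version of Ornstein's factor theorem~\cite{Tho}; see also~\cite{Kie}.

\begin{thm}[Thouvenot]\label{thm:Tho}
Let $\bX$ be an aperiodic ergodic system, and let $\bU$ be a finite-entropy factor of $\bX\times\bB(\infty)$ which contains $\bX$. Then $\bU$ is isomorphic to $\bX\times\bB(h(\bU)-h(\bX))$ by a map which fixes $\bX$.
\end{thm}

This is often stated with a finite-entropy Bernoulli shift in place of $\bB(\infty)$. The form above follows because relatively finitely determined processes are closed under relative $\bar d$-limits.

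\head{Scenery entropy.}
The last result that we quote is used only to show that systems are \emph{not} isomorphic.

\begin{thm}[Austin]\label{thm:Aus}
Let $p$ be a step law of period one and let $0<s,s'<\infty$. If $\bR(p,s)\cong\bR(p,s')$, then $s=s'$.
\end{thm}

This is a special case of~\cite[Theorem~A]{Aus1}. That theorem is stated for sceneries which are flows, and every Bernoulli shift embeds in a flow. It assumes an invariance principle for the walk together with its local time, which is classical for finitely supported walks~\cite{Bor}.

\section{From joinings to isomorphisms}\label{sec:link}

A \textbf{link} between systems $\bX$ and $\bX'$ is a system $\bY$, with factor maps onto both, such that
\begin{itemize}
\item there is a factor map $\bX\times\bB(\infty)\to\bY$ whose composition with $\bY\to\bX$ is the projection onto $\bX$;
\item the same holds with $\bX'$ in place of $\bX$.
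\end{itemize}
Thus a single joining of $\bX$ and $\bX'$ can be sampled from either side, equivariantly, with the help of an \iid\ process.

\begin{prop}\label{prop:link}
Let $\bX=p\ltimes T$ and $\bX'=p'\ltimes T'$, where $T$ and $T'$ are ergodic and $H(p)\ge H(p')$. If there is a link between $\bX$ and $\bX'$, then $\bX\cong\bX'\times\bB(H(p)-H(p'))$.
\end{prop}

We first isolate the part of $\bX$ which matters.

\begin{lemma}\label{lem:core}
Let $\bX=p\ltimes T$ with $T$ ergodic, and let $\epsilon>0$. Then $\bX$ has an aperiodic factor $\bX^\circ$ with $h(\bX^\circ)<\epsilon$ such that $\bX\cong\bX^\circ\times\bB(H(p)-h(\bX^\circ))$ by a map which fixes $\bX^\circ$. Moreover, $\xi_0$ is cohomologous to an integer-valued function $f$ on $\bX^\circ$.
\end{lemma}

\begin{proof}
Fix distinct $u,v$ in the support of $p$ and a large integer $j$. Call $t$ a marker if the word $u^jv$ starts at $t$ in $\xi$. Cut $\xi$ into blocks, each running from one marker up to, but not including, the next. If $t$ is a marker, let $W_t$ record the length and the sum of the block which starts at $t$. Otherwise let $W_t:=0$.

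Two occurrences of $u^jv$ cannot overlap, so the blocks form a renewal sequence. Hence, given $W$, the blocks are independent, and the law of each depends only on its recorded length and sum. The process $W$ is a non-constant factor of an \iid\ process, so it is aperiodic and ergodic. By Theorem~\ref{thm:MS}, $\xi$ is isomorphic to $W\times\bB(H(p)-h(W))$ by a map which fixes $W$.

Let $\alpha$ be the density of markers, which tends to $0$ as $j\to\infty$. The length of a block has mean $1/\alpha$, and its sum is at most $C$ times its length in absolute value. Therefore $h(W)\le H(W_0)=O(\alpha\log(1/\alpha))$, which is less than $\epsilon$ for large $j$.

Let $t\le0$ be the last marker at or before $0$, and put $G:=\xi_t+\dots+\xi_{-1}$. Then
\[ f:=\xi_0+G-G\circ\theta \]
equals the sum of the block containing $0$ if $1$ is a marker, and vanishes otherwise. In particular, $f$ is a function of $W$. The map $(\xi,\omega)\mapsto(\xi,T^{-G}\omega)$ conjugates $\bX$ to the skew product $(\xi,\omega)\mapsto(\theta\xi,T^f\omega)$. Let $\bX^\circ$ be the factor of the latter given by $(W,\omega)$. Then $\bX\cong\bX^\circ\times\bB(H(p)-h(W))$, and comparing entropies gives $h(\bX^\circ)=h(W)$.
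\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:link}]
Apply Lemma~\ref{lem:core} to both systems with $\epsilon=H(p')/2$. Let $\bU$ be the factor of the link $\bY$ generated by $\bX^\circ$ and $\bX'^\circ$. Then $h(\bU)<H(p')\le H(p)$.

The system $\bY$ is a factor of $\bX\times\bB(\infty)\cong\bX^\circ\times\bB(\infty)$, by a map which fixes $\bX^\circ$. Theorem~\ref{thm:Tho} thus gives $\bU\cong\bX^\circ\times\bB(h(\bU)-h(\bX^\circ))$. It follows that
\begin{equation}\label{eq:split}
\bX\cong\bX^\circ\times\bB(H(p)-h(\bX^\circ))\cong\bU\times\bB(H(p)-h(\bU)),
\end{equation}
by maps which fix $\bX^\circ$. In the same way, $\bX'\cong\bU\times\bB(H(p')-h(\bU))$ by a map which fixes $\bX'^\circ$. The proposition follows.
\end{proof}

\section{Matching the two sceneries}\label{sec:match}

In this section and the next we work under the assumptions of Theorem~\ref{thm:main}. We may assume that $\gamma\le\frac12$, and we put $\eta:=\gamma/8$. By (T2), the number $m:=\E\ell/\sigma$ also equals $\E\ell'/\sigma'$.

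\subsection{Configurations}
Each $q\in Q$ cuts two copies of $\Z$, the \textbf{first line} and the \textbf{second line}, into floors. Let $z_0=z'_0=0$, and for $i\in\Z$ let $z_{i+1}-z_i=\ell(R^iq)$ and $z'_{i+1}-z'_i=\ell'(R^iq)$. \textbf{Floor $i$} consists of the sites $[z_i,z_{i+1})$ of the first line and the sites $[z'_i,z'_{i+1})$ of the second. We set $Z_i:=z_i/\sigma-z'_i/\sigma'$ for all $i\in\Z$, which agrees with (T2). The scenery seen from a site $x$ of the first line is $T^x(q,0)$, and similarly for the second line.

For $J\subset\Z$, a \textbf{$J$-configuration} is a triple $(q,(y_t)_{t\in J},(y'_t)_{t\in J})$, where $y_t$ and $y'_t$ are sites of the two lines. We identify configurations which differ by powers of the \textbf{rebasing map}
\[ \big(q,(y_t),(y'_t)\big)\mapsto\big(Rq,\,(y_t-\ell(q)),\,(y'_t-\ell'(q))\big), \]
which only renumbers the floors. For any $t\in J$, requiring $y_t$ to lie in floor $0$ selects one representative from each class. So does requiring $y'_t$ to lie in floor $0$.

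For finite $J$, rebasing preserves the product of $\nu$ with counting measure. The integral of a non-negative invariant function is therefore the same over each of these sets of representatives. We describe measures on $J$-configurations by such functions, and we write $\|\cdot\|$ for the resulting $L^1$ norm.

\subsection{A balanced matching}
We give mass $1/\sigma$ to each site of the first line and mass $1/\sigma'$ to each site of the second, and we match these masses exactly.

\begin{lemma}\label{lem:match}
There is a measurable function $w_q(x,x')\ge0$, invariant under rebasing, with the following properties for almost every $q$.
\begin{enumerate}
\item[(a)] $\sum_{x'}w_q(x,x')=1/\sigma$ for every $x$, and $\sum_xw_q(x,x')=1/\sigma'$ for every $x'$.
\item[(b)] If $w_q(x,x')>0$, then $a'x\equiv ax'\pmod d$.
\end{enumerate}
Moreover, under the probability measure $w/m$ on triples $(q,x,x')$, the floor numbers of $x$ and $x'$ differ by at least $k$ with probability at most $Ck^{-\gamma}$.
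\end{lemma}

\begin{proof}
For $r\in\Z/d\Z$, let class $r$ consist of the sites $x\equiv ar$ of the first line and the sites $x'\equiv a'r$ of the second. By (T1), rebasing permutes the classes. We match each class separately, which ensures (b).

Fix a class, and draw the graph of a continuous function with slopes $\pm1$ by going through the floors in increasing order. In each floor, first draw an ascending segment of length $1/\sigma$ for each site of the class on the first line, from left to right. Then draw a descending segment of length $1/\sigma'$ for each site of the class on the second line. Lengths are measured horizontally.

Discard the countably many heights at which segments end. Pair each ascending point with the first later point of the same height, if there is one. That point is descending. The pairing is injective and is made of pieces of reflections, so it preserves length. Let $w_q(x,x')$ be the length of the part of the segment of $x$ which is paired with the segment of $x'$. This function is invariant under rebasing.

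Consider the part of the graph which comes from floors $0,\dots,k-1$. An interval of $n$ sites on either line contains $n/d+O(1)$ sites of the class. Hence the graph rises by $Z_j/d+O(1)$ between the start of floor $0$ and the start of floor $j$, and its oscillation on this part is at most $C(1+\max_{0\le j\le k}|Z_j|)$. The ascending points which have no partner within this part have distinct heights. Their total length is therefore at most the oscillation. The same holds for the descending points.

Call a point $k$-far if it is unpaired, or if its floor number differs from that of its partner by at least $k$. A $k$-far point in floors $0,\dots,k-1$ has no partner in these floors. Summed over the classes, the expected length of the $k$-far points is the same in every floor. By (T2), it is at most $Ck^{1-\gamma}/k=Ck^{-\gamma}$. Letting $k\to\infty$ shows that almost every point is paired, which proves (a). In particular, $w/m$ has total mass $\E\ell/(\sigma m)=1$, and the last assertion follows from the same bound.
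\end{proof}

\subsection{Letting either walker lead}
For $J=\{t_0<\dots<t_k\}$, define two probability measures on $J$-configurations by
\begin{align*}
A_J&:=\frac1{m\sigma}\prod_{j=1}^kp_{t_j-t_{j-1}}(y_{t_j}-y_{t_{j-1}})\prod_{t\in J}\sigma w_q(y_t,y'_t),\\
A'_J&:=\frac1{m\sigma'}\prod_{j=1}^kp'_{t_j-t_{j-1}}(y'_{t_j}-y'_{t_{j-1}})\prod_{t\in J}\sigma' w_q(y_t,y'_t).
\end{align*}
Under $A_J$, the first walker performs a $p$-walk in a stationary scenery. At each time in $J$, the second walker is placed independently according to the matching. Under $A'_J$, the roles are reversed. By Lemma~\ref{lem:match}(a), each family is consistent under deleting times from $J$, and both have one-time marginal $w/m$. The two descriptions nearly agree when the times are far apart.

\begin{lemma}\label{lem:tv}
We have $\|A_J-A'_J\|\le C\sum_{j=1}^k(t_j-t_{j-1})^{-\eta}$.
\end{lemma}

\begin{proof}
Both measures describe Markov chains with one-time marginal $w/m$. Replace the transitions of one by those of the other, one at a time. The $j$-th replacement changes the measure by $\|A_{\{t_{j-1},t_j\}}-A'_{\{t_{j-1},t_j\}}\|$ in norm. It therefore suffices to treat $J=\{0,n\}$, with $n$ large.

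Drop $J$ from the notation, and use the representatives with $y_0$ in floor $0$. Then
\[ A-A'=\tfrac1m\,w_q(y_0,y'_0)\,w_q(y_n,y'_n)\big(\sigma p_n(y_n-y_0)-\sigma'p'_n(y'_n-y'_0)\big). \]
Put $\Delta:=|(y_n-y_0)/\sigma-(y'_n-y'_0)/\sigma'|$, and consider the event
\[ E:=\big\{|y_n-y_0|\le n^{1/2+\eta},\ \ \Delta\le n^{1/2-2\eta}\big\}. \]
Since $A$ and $A'$ are probability measures,
\[ \tfrac12\|A-A'\|=\int(A-A')^+\le\int_E|A-A'|+A(E^c). \]

We begin with the integral over $E$. Suppose that both factors of $w$ are positive. By Lemma~\ref{lem:match}(b), $y_n-y_0\equiv an$ modulo $d$ if and only if $y'_n-y'_0\equiv a'n$. If neither congruence holds, the bracket in the formula for $A-A'$ vanishes. If both hold, \eqref{eq:llt} bounds its absolute value by $C(1+\Delta)/n$. Summing first over $y'_n$ and then over $y_n$ gives
\[ \int_E|A-A'|\le Cn^{-1/2-2\eta}\cdot n^{1/2+\eta}=Cn^{-\eta}. \]

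We turn to $A(E^c)$. For $t\in\{0,n\}$, let $i_t$ and $i'_t$ be the floor numbers of $y_t$ and $y'_t$. The heights are bounded, so
\[ y_t/\sigma-y'_t/\sigma'=Z_{i_t}+O(1+|i_t-i'_t|). \]
As $i_0=0$, we get $\Delta\le|Z_{i_n}|+C(1+|i_0-i'_0|+|i_n-i'_n|)$. Also $|i_n|\le|y_n-y_0|$, and $n^{1/4}=o(n^{1/2-2\eta})$. Hence, for large $n$, one of the following occurs on $E^c$:
\begin{itemize}
\item $|y_n-y_0|>n^{1/2+\eta}$. This has probability at most $Cn^{-2\eta}$, by Chebyshev's inequality.
\item $|i_t-i'_t|\ge n^{1/4}$ for $t=0$ or $t=n$. This has probability at most $Cn^{-\gamma/4}$, by Lemma~\ref{lem:match}.
\item $\max\{|Z_i|:|i|\le n^{1/2+\eta}\}\ge\frac12n^{1/2-2\eta}$.
\end{itemize}
The bound in (T2) extends to negative indices by stationarity, and the law of $q$ under $A$ has bounded density with respect to $\nu$. By Markov's inequality, the third event has probability at most
\[ Cn^{(1/2+\eta)(1-\gamma)-1/2+2\eta}\le Cn^{3\eta-\gamma/2}=Cn^{-\eta}. \]
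Thus $A(E^c)\le Cn^{-\eta}$, as required.
\end{proof}

\section{A stationary coupling of the two walks}\label{sec:couple}

The time shift acts on $\Z$-configurations. The map which sends a configuration to the increments of $y$ and the scenery $T^{y_0}(q,0)$ is well defined, and it carries the time shift to the transformation $\bX=p\ltimes T$. There is a similar map for $y'$ and $\bX'=p'\ltimes T'$.

\begin{prop}\label{prop:couple}
There is a shift-invariant probability measure on $\Z$-configurations which, with these two maps, is a link between $\bX$ and $\bX'$.
\end{prop}

We first describe a coupling of two bridges which treats the two walkers symmetrically. We then sample it from one side, pass to infinite volume, and check that the result does not depend on the side.

\begin{proof}
Let $L=(L_t)_{t\in\Z}$ be \iid, with $\Pr(L_t\ge k)=2^{-k}$ for $k\ge0$. A \textbf{$k$-cell} is a closed interval between two consecutive points of $\{t:L_t\ge k\}$. We regard the level $k$ as part of the data of a cell. The $0$-cells are the unit intervals. For $k\ge1$, a $k$-cell $I$ is divided into $(k-1)$-cells, its \textbf{children}. We write $\partial I$ for the two endpoints of $I$, write $J(I)$ for the set of endpoints of its children, and put $J^\circ(I):=J(I)\setminus\partial I$. Every time $t$ belongs to $J^\circ(I)$ for exactly one cell $I$.

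\head{The coupling in a cell.}
Fix $L$ and a cell $I$ of length $n$. A $\partial I$-configuration $e$ is \textbf{admissible} if its two displacements have positive probability under $p_n$ and $p'_n$, respectively. For admissible $e$, we define a law $\Lambda_I(\cdot\mid e)$ on the $I$-configurations which extend $e$, by induction on the level. For a $0$-cell there is nothing to choose.

Suppose that the level is positive. Let $\mathbf y$ and $\mathbf y'$ denote the positions of the two walkers at the times in $J^\circ(I)$. Let $b(\mathbf y)$ and $b'(\mathbf y')$ be their probability mass functions under the $p$-bridge and the $p'$-bridge with the endpoints given by $e$. Put
\[ \kappa(\mathbf y,\mathbf y'):=\prod_{t\in J^\circ(I)}\sigma w_q(y_t,y'_t),\qquad
\kappa'(\mathbf y,\mathbf y'):=\prod_{t\in J^\circ(I)}\sigma' w_q(y_t,y'_t),\qquad
c:=\min\{b\kappa,\,b'\kappa'\}. \]
The marginals $c_1$ and $c_2$ of $c$ satisfy $c_1\le b$ and $c_2\le b'$. Writing $|c|$ for the total mass of $c$, we see that
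\[ \pi:=c+\frac{(b-c_1)\otimes(b'-c_2)}{1-|c|} \]
is a coupling of $b$ and $b'$. The second term is omitted if $|c|=1$. To sample from $\Lambda_I(\cdot\mid e)$, first draw $(\mathbf y,\mathbf y')$ from $\pi$. This gives every child $I'$ admissible endpoint data $e'$. Then fill in the children independently according to $\Lambda_{I'}(\cdot\mid e')$. This definition is unchanged when the two walkers are interchanged.

\head{Sampling from the first walker.}
Start from a sample of $\bX$, that is, from $\xi$ and a point $(q,y_0)$ of the tower. Define the path $y$ by $y_{t+1}-y_t=\xi_t$. Independently of this, take $L$ and uniform random variables $V_t,V_{t,k},V'_{t,k}$ for $t\in\Z$ and $k\ge1$, all independent. Together, these auxiliary variables form a copy of $\bB(\infty)$. All draws below are made by inverting distribution functions in the lexicographic order, so that they commute with rebasing.

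Use $V_t$ to draw a site $D_t$ of the second line from the law $\sigma w_q(y_t,\cdot)$. We call $D_t$ the \textbf{default} position at time $t$. For every finite $J$, the configuration $(q,y_J,D_J)$ has law $A_J$.

Suppose that $y'$ has been assigned admissible values at the endpoints of a $k$-cell $I$, where $k\ge1$, and let $t$ be the left endpoint of $I$. Let $\mathbf D$ denote the default positions at the times in $J^\circ(I)$. We \textbf{accept} if
\begin{equation}\label{eq:accept}
V_{t,k}<\frac{c(\mathbf y,\mathbf D)}{b(\mathbf y)\,\kappa(\mathbf y,\mathbf D)},
\end{equation}
in which case we set $\mathbf y':=\mathbf D$. Otherwise we use $V'_{t,k}$ to draw $\mathbf y'$ from $(b'-c_2)/(1-|c|)$. We then repeat the procedure in each child.

If $y$ is a bridge on $I$ given the endpoint data $e$, then this procedure produces the law $\Lambda_I(\cdot\mid e)$. Indeed, given $\mathbf y$, the probability of the outcome $\mathbf y'$ is
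\[ \frac{c(\mathbf y,\mathbf y')}{b(\mathbf y)}+\Big(1-\frac{c_1(\mathbf y)}{b(\mathbf y)}\Big)\frac{(b'-c_2)(\mathbf y')}{1-|c|}=\frac{\pi(\mathbf y,\mathbf y')}{b(\mathbf y)}. \]
This step does not look at $y$ inside the children. Hence, given $(\mathbf y,\mathbf y')$, the pieces of $y$ in the children are independent bridges. Different children use disjoint sets of fresh auxiliary variables, so the claim follows by induction.

\head{Large cells accept.}
Call a cell of positive level \textbf{good} if the default positions at its endpoints are admissible and, with these endpoint data, \eqref{eq:accept} holds. Fix $L$ and such a cell $I$, and write $J=J(I)$. Set $c:=0$ when $e$ is not admissible. The probability that $I$ is good is $\int|c|\,dA_{\partial I}$.

For admissible $e$ we have $A_J=A_{\partial I}\,b\kappa$ and $A'_J=A'_{\partial I}\,b'\kappa'$. For other $e$, one of $A_J$ and $A'_J$ vanishes. In both cases,
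\[ \min\{A_J,A'_J\}\le\max\{A_{\partial I},A'_{\partial I}\}\cdot c. \]
Integrating, and using $|c|\le1$, we obtain
\[ \int|c|\,dA_{\partial I}\ge1-\tfrac12\|A_J-A'_J\|-\tfrac12\|A_{\partial I}-A'_{\partial I}\|\ge1-\|A_J-A'_J\|. \]
By Lemma~\ref{lem:tv}, the probability that $I$ is not good is at most $C\sum_{I'}|I'|^{-\eta}$, where the sum is over the children of $I$ and $|I'|$ denotes length.

Now let $L$ be random, and let $I_k$ be the $k$-cell containing $[0,1]$. Its children are $I_{k-1}$ and some of the $(k-1)$-cells on either side. The $j$-th one on a given side is a child with probability $2^{-j}$, independently of its length. That length is a geometric random variable $N$ of mean $2^{k-1}$, and $|I_{k-1}|$ stochastically dominates $N$. Since $\E N^{-\eta}\le(\E N^{-1/2})^{2\eta}\le C2^{-\eta k}$, we conclude that
\[ \Pr(I_k\text{ is not good})\le C2^{-\eta k}. \]
By the Borel--Cantelli lemma, almost surely $I_k$ is good for all large $k$.

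\head{The infinite-volume limit.}
When the default positions at the endpoints of $I_k$ are admissible, let $y'^{(k)}$ be the path on $I_k$ obtained by running the procedure from them. If $I_{k+1}$ is good, then its child $I_k$ receives the default positions at its endpoints. In that case $y'^{(k+1)}$ extends $y'^{(k)}$. The cells $I_k$ increase to $\Z$, so the paths $y'^{(k)}$ almost surely stabilize to a path $y'$ on $\Z$.

The $k$-cells containing $[0,1]$ and $[1,2]$ coincide for large $k$. The construction therefore commutes with the time shift. We have obtained a factor map from $\bX\times\bB(\infty)$ to $\Z$-configurations which retains $\bX$. Let $\lambda$ be the law of its output. Interchanging the two walkers gives a factor map from $\bX'\times\bB(\infty)$ which retains $\bX'$. Let $\lambda'$ be the law of its output.

\head{The two laws agree.}
Given $L$, the law of $(q,y_{I_k},y'^{(k)})$, restricted to the event that $y'^{(k)}$ is defined, is
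\[ \int_{e\text{ admissible}}\Lambda_{I_k}(\cdot\mid e)\,A_{\partial I_k}(de). \]
The corresponding law in the second construction is given by the same formula with $A'_{\partial I_k}$ in place of $A_{\partial I_k}$, because $\Lambda_{I_k}$ is symmetric. By Lemma~\ref{lem:tv}, the two differ by at most $C|I_k|^{-\eta}$ in total variation, and the expectation of this bound tends to $0$.

Fix a finite set of times. With probability tending to one as $k\to\infty$, it lies in $I_k$, and the $k$-th approximation is defined and agrees there with the limit. This holds in both constructions. Hence $\lambda$ and $\lambda'$ have the same finite-dimensional marginals, and $\lambda=\lambda'$ is the required link.
\end{proof}

\section{Completing the proofs}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Propositions~\ref{prop:couple} and~\ref{prop:link}.
\end{proof}

To apply this theorem, we realize two Bernoulli sceneries as towers over one base.

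\begin{prop}\label{prop:stable}
Let $p$ and $p'$ be step laws of the same period with $H(p)\ge H(p')$, and suppose that $0<\sigma s=\sigma's'<\infty$. Then $\bR(p,s)\cong\bR(p',s')\times\bB(H(p)-H(p'))$.
\end{prop}

\begin{proof}
Choose $m$ large, and in particular so that $m\sigma s>\log9$. Let $\ell$ be a random variable of mean $m\sigma$ whose support consists of three consecutive positive terms of the progression $a+d\Z$. Let $\ell'$ be independent of it, with mean $m\sigma'$, and supported in the same way on $a'+d\Z$. Add an independent finite-valued variable $\zeta$ such that $H(\ell,\ell',\zeta)=m\sigma s$.

Let $(Q,\nu,R)$ be the Bernoulli shift whose symbols are distributed as $(\ell,\ell',\zeta)$, with the heights read from the symbol at the origin. Then (T1) holds, since both sides are congruent to $aa'$. Condition (T2) holds with $\gamma=\frac12$, by Doob's inequality.

The tower $T$ is an irreducible finite-state Markov chain. Two consecutive terms of $a+d\Z$ are coprime, so this chain is aperiodic, and hence Bernoulli~\cite{FO}. Its entropy is $m\sigma s/\E\ell=s$. Similarly, $T'$ is Bernoulli with entropy $m\sigma s/(m\sigma')=s'$. Now apply Theorem~\ref{thm:main}.
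\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
Let $n$ be a multiple of $dd'$. The sum of $n$ steps of law $p$ is divisible by $d$. After dividing by $d$, it has a step law $\hat p$ of period one and standard deviation $\sigma\sqrt n/d$. Apply Theorem~\ref{thm:MS} to the process of consecutive $n$-tuples of steps, with $W$ the process of their sums and with intervals of length one. Since the $d$-th power of $\bB(s)$ is $\bB(ds)$, this gives
\begin{equation}\label{eq:power}
\bR(p,s)^n\cong\bR(\hat p,ds)\times\bB(nH(p)-H(\hat p)),
\end{equation}
where the exponent denotes a power of the transformation. The same holds for $p'$.

For $\bR(\hat p,ds)$, the product of the standard deviation and the scenery entropy is $\sigma s\sqrt n$. Thus, if~\eqref{eq:inv} holds, then Proposition~\ref{prop:stable} and~\eqref{eq:power} show that the $n$-th powers are isomorphic.

Conversely, suppose that the $n$-th powers are isomorphic for some $n$. Then $H(p)=H(p')$, and we may replace $n$ by a multiple of $dd'$. Put $s'':=\sigma's'/\sigma$. By the first part,
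\[ \bR(p,s)^n\cong\bR(p',s')^n\cong\bR(p,s'')^n. \]
By~\eqref{eq:power}, this system is a link between $\bR(\hat p,ds)$ and $\bR(\hat p,ds'')$. These two systems are therefore isomorphic, by Proposition~\ref{prop:link}. Theorem~\ref{thm:Aus} gives $s=s''$, that is, $\sigma s=\sigma's'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The ``if'' direction is contained in Proposition~\ref{prop:stable}. The ``only if'' direction is the case $n=1$ of the second assertion of Corollary~\ref{cor:powers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle}]
Take $Q$ to be a single point and $\ell=\ell'=1$. Then (T1) and (T2) hold, and $\bX$ and $\bX'$ are the two \iid\ processes. On the link $\bY$ of Proposition~\ref{prop:couple}, the function $y_0-y'_0$ is well defined, and its coboundary is $\xi_0-\xi'_0$.

Let $\bU$ be as in the proof of Proposition~\ref{prop:link}, and let $f$ and $f'$ be the functions on $\bX^\circ$ and $\bX'^\circ$ given by Lemma~\ref{lem:core}. Then $f-f'=F\circ\theta-F$ for some integer-valued function $F$ on $\bY$. The left side is measurable with respect to the invariant factor $\bU$. The identity therefore remains true when $F$ is replaced by the smallest median of its conditional law given $\bU$. So $f$ and $f'$ are cohomologous on $\bU$.

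By~\eqref{eq:split} and its primed version, both $\bX$ and $\bX'$ are isomorphic to $\bU\times\bB(H(p)-h(\bU))$. These isomorphisms make $\xi_0$ cohomologous to $f$, and $\xi'_0$ cohomologous to $f'$. Composing them gives the required isomorphism and the function $g$. Finally, the map $(\xi,\omega)\mapsto(\xi',T^{-g(\xi)}\omega)$ is an isomorphism from $p\ltimes T$ to $p'\ltimes T$.
\end{proof}

\section{Further remarks and open problems}\label{sec:open}

\subsection{Walks of different periods}
We used the equality of the periods to compare the two local limit theorems in Lemma~\ref{lem:tv}. By Corollary~\ref{cor:powers}, an invariant which detects the period would have to be lost on passing to a power.

\begin{quest}
If $\bR(p,s)$ and $\bR(p',s')$ are isomorphic, must $p$ and $p'$ have the same period?
\end{quest}

\subsection{Slower rates}
Any two Kakutani equivalent sceneries are towers over a common base, with integrable heights. In general there is then no rate in (T2), while our use of the Borel--Cantelli lemma requires errors which are summable over dyadic scales.

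\begin{quest}
Does Theorem~\ref{thm:main} remain true if \textup{(T2)} is replaced by $\E\ell/\sigma=\E\ell'/\sigma'$?
\end{quest}

\subsection{Planar walks}
Centered walks in random sceneries on $\Z^2$ are also non-Bernoulli~\cite{dHS}. For a planar walk with covariance matrix $\Sigma$, the growth of the range suggests that $s\sqrt{\det\Sigma}$ should take the place of $\sigma s$.

\begin{quest}
Do $H(p)$ and $s\sqrt{\det\Sigma}$ classify centered, aperiodic, finitely supported walks in \iid\ sceneries on $\Z^2$?
\end{quest}

\subsection{Finitary isomorphisms}
The isomorphism of Theorem~\ref{thm:MS} is finitary, but our argument does not give finitary isomorphisms. No finite window shows that all sufficiently large cells are good, and Theorem~\ref{thm:Tho} is a measurable statement.

\begin{quest}
Which random walks in finite-valued \iid\ sceneries are finitarily isomorphic?
\end{quest}

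\begin{thebibliography}{99}
\bibitem{Aar} J. Aaronson, \emph{Relative complexity of random walks in random sceneries}, Ann. Probab. \textbf{40} (2012).
\bibitem{AK} J. Aaronson and M. Keane, \emph{Isomorphism of random walks}, Israel J. Math. \textbf{87} (1994).
\bibitem{Aus1} T. Austin, \emph{Scenery entropy as an invariant of RWRS processes}, arXiv:1405.1468.
\bibitem{Aus2} T. Austin, \emph{Measure concentration and the weak Pinsker property}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{128} (2018).
\bibitem{Bor} A. N. Borodin, \emph{On the asymptotic behavior of local times of recurrent random walks with finite variance}, Theory Probab. Appl. \textbf{26} (1982).
\bibitem{FO} N. A. Friedman and D. S. Ornstein, \emph{On isomorphism of weak Bernoulli transformations}, Adv. Math. \textbf{5} (1970).
\bibitem{HHR} D. Heicklen, C. Hoffman and D. J. Rudolph, \emph{Entropy and dyadic equivalence of random walks on a random scenery}, Adv. Math. \textbf{156} (2000).
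\bibitem{dHS} F. den Hollander and J. E. Steif, \emph{Mixing properties of the generalized $T,T^{-1}$-process}, J. Anal. Math. \textbf{72} (1997).
\bibitem{HP} A. E. Holroyd and Y. Peres, \emph{Extra heads and invariant allocations}, Ann. Probab. \textbf{33} (2005).
\bibitem{Kak} S. Kakutani, \emph{Random ergodic theorems and Markoff processes with a stable distribution}, Proc. Second Berkeley Symposium (1951).
\bibitem{Kal} S. A. Kalikow, \emph{$T,T^{-1}$ transformation is not loosely Bernoulli}, Ann. of Math. \textbf{115} (1982).
\bibitem{KS} M. Keane and M. Smorodinsky, \emph{Bernoulli schemes of the same entropy are finitarily isomorphic}, Ann. of Math. \textbf{109} (1979).
\bibitem{Kie} J. C. Kieffer, \emph{A simple development of the Thouvenot relative isomorphism theory}, Ann. Probab. \textbf{12} (1984).
\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, \emph{An approximation of partial sums of independent RV's, and the sample DF.~I}, Z. Wahrsch. Verw. Gebiete \textbf{32} (1975).
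\bibitem{Mei} I. Meilijson, \emph{Mixing properties of a class of skew-products}, Israel J. Math. \textbf{19} (1974).
\bibitem{Mes} L. D. Meshalkin, \emph{A case of isomorphism of Bernoulli schemes}, Dokl. Akad. Nauk SSSR \textbf{128} (1959).
\bibitem{MS} T. Meyerovitch and Y. Spinka, \emph{Entropy-efficient finitary codings}, J. Mod. Dyn. \textbf{20} (2024); arXiv:2201.06542.
\bibitem{Orn} D. S. Ornstein, \emph{Ergodic theory, randomness, and dynamical systems}, Yale University Press, 1974.
\bibitem{Pet} V. V. Petrov, \emph{Sums of independent random variables}, Springer, 1975.
\bibitem{Tho} J.-P. Thouvenot, \emph{Quelques propri\'et\'es des syst\`emes dynamiques qui se d\'ecomposent en un produit de deux syst\`emes dont l'un est un sch\'ema de Bernoulli}, Israel J. Math. \textbf{21} (1975).
\end{thebibliography}

\end{document}
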